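\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Defocusing NLS below $L^2$]{The defocusing mass-subcritical Schr\"odinger equation:
Ill-posedness and non-uniqueness below $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation $i\partial_tu+\Delta u=|u|^{p-1}u$ on $\R^d$, where
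$d=2,3$ and $2\le p<1+4/d$. The equation is globally well-posed in $L^2$, and its scaling index is negative. We
prove that for no $s<0$ does the flow extend continuously to $H^s(\R^d)$. In fact, there are arbitrarily small
data in $H^s$ with two different solutions in $C([0,1];H^s)$, each of which is a strong limit of finite energy
solutions. This contrasts with the cubic equation on the line, which is well-posed in the whole subcritical range.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the defocusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
\begin{cases}
i\partial_tu+\Delta u=F(u):=|u|^{p-1}u,\quad x\in\R^d,\ t>0,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
in the mass-subcritical range $1<p<1+4/d$. Solutions in $H^1$ conserve the mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\frac12\int|\nabla u|^2\,dx+\frac1{p+1}\int|u|^{p+1}\,dx.
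\]
The basic low regularity result is due to Tsutsumi \cite{Ts} (see also \cite[Chapter 4]{Ca}).

\begin{theorem}\label{L2}
Let $1<p<1+4/d$. For every $T>0$, the map $u_0\mapsto u$ extends continuously from $H^1(\R^d)$ to a map
$L^2(\R^d)\to C([0,T];L^2(\R^d))$.
\end{theorem}

We ask whether $L^2$ can be replaced by $H^s$ for some $s<0$. Scaling does not forbid this. If $u$ is a solution,
so is $\lambda^{2/(p-1)}u(\lambda^2t,\lambda x)$, and the invariant space is $\dot H^{s_c}$ with
\[
s_c=\frac d2-\frac2{p-1}<0.
\]
For instance, $s_c=-1$ if $d=p=2$. The Galilean symmetry singles out $L^2$, but what it obstructs is
\emph{uniform} continuity of the flow; see Kenig, Ponce and Vega \cite{KPV} and Christ, Colliander and Tao
\cite{CCT1,CCT2}.

The difference between the two notions is real. For $d=1$ and $p=3$, where $s_c=-1/2$, a priori bounds below $L^2$
were found by Koch and Tataru \cite{KT} and by Christ, Colliander and Tao \cite{CCT3}. Harrop-Griffiths, Killip and
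Vi\c san \cite{HKV} then used complete integrability to prove global well-posedness, with a continuous flow, for
all $s>-1/2$. Ifrim, Martinez and Tataru \cite{IMT} have recently studied small data in negative Sobolev spaces
for general defocusing cubic flows on the line. In higher dimensions there are positive results for radial data,
see Hidano \cite{Hi}. On the negative side, norm inflation is known for various powers below the scaling index, or
for sufficiently negative $s$; see \cite{CCT2}, Carles, Dumas and Sparber \cite{CDS} and Kishimoto \cite{Ki}.
Christ \cite{Ch} proved non-uniqueness of generalized solutions of a cubic equation on the circle. To our
knowledge, none of these works decides whether \eqref{nls} is well-posed when $d\ge2$ and $s<0$ is close to zero.

We answer this question when the derivative of $F$ is locally Lipschitz, that is, when $p\ge2$. For $d\ge2$, such
powers are mass-subcritical only if $d=2$ or $d=3$.

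\begin{theorem}\label{main}
Let $d\in\{2,3\}$, $2\le p<1+4/d$, $s<0$ and $\varepsilon>0$. There exist $u_0\in H^s\cap L^2_{\rm loc}(\R^d)$ with
$\|u_0\|_{H^s}\le\varepsilon$, and two sequences $u_n,\tilde u_n\in C(\R;H^1(\R^d))$ of solutions of the equation
in \eqref{nls}, such that the following hold.
\begin{itemize}
\item[(i)] $u_n(0)\to u_0$ in $H^s$, and $\|u_n(0)-\tilde u_n(0)\|_{L^2}\to0$.
\item[(ii)] $u_n\to u$ and $\tilde u_n\to\tilde u$ in $C([0,1];H^s)$ and in $C([0,1];L^2_{\rm loc})$. Both limits
belong to $L^2([0,1];L^\infty_{\rm loc})$ and solve \eqref{nls} in the sense of distributions.
\item[(iii)] $u(t)\ne\tilde u(t)$ along a sequence of times $t\downarrow0$.
\end{itemize}
\end{theorem}

Hence the space $L^2$ in Theorem \ref{L2} is optimal in the Sobolev scale.

\begin{corollary}
Let $d$ and $p$ be as above, $s<0$ and $T>0$. The flow of \eqref{nls} has no continuous extension to any
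neighborhood of the origin in $H^s(\R^d)$, even as a map into $\mathcal D'((0,T)\times\R^d)$.
\end{corollary}

\begin{remark}
No norm inflation is involved: $u$ and $\tilde u$ stay bounded in $H^s$. Their nonlinearities are locally
integrable functions, so no generalized notion of solution is needed.
\end{remark}

Our data are sums of wave packets with rapidly increasing frequencies $V_1\ll V_2\ll\cdots$. The $j$-th packet has
mass $V_j^{O(\delta)}$, where $\delta\ll|s|$, so it is small in $H^s$. At a time $t_j$ it is crossed by packet
$j+1$, which perturbs it by about $1/V_{j+1}$. The perturbation depends on the state of packet $j+1$. Packet $j$
is exponentially unstable, and it amplifies the information received before crossing packet $j-1$. The times
$t_j$ tend to zero. A tiny change in packet $n$ therefore produces a change in packet $j$ whose size does not
depend on $n$. Such a loss of predictability in finite time was proposed for fluids by Lorenz \cite{Lo}.

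There are three difficulties. First, the defocusing equation has no solitary waves to serve as unstable packets.
We use a slowly modulated periodic wave train, which is unstable through the decay process of Beliaev \cite{Be}.
As in Grenier \cite{Gr}, we solve the equation to high order. Second, the amplified perturbation must be coupled
to an unstable direction of the next packet. We do this with a small third packet that is present at each
collision. Third, we lose all precise information on a packet shortly after it has been used. To show that it does
not disturb the others, we combine Bourgain's bilinear estimate \cite{Bo} with an almost conservation law, in the
spirit of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, for the energy of each packet in its own
Galilean frame.

Section \ref{prelim} fixes the notation and collects the linear estimates. Solutions made of many packets are
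described in Section \ref{packets}, and the unstable packet is built in Section \ref{unstable}. Section
\ref{proofmain} contains the proof of Theorem \ref{main}.

\section{Notation and Preliminaries}\label{prelim}

From now on $d$ and $p$ are as in Theorem \ref{main}. We may assume $-1<s<0$. We write $\|\cdot\|_q$ for the norm of
$L^q(\R^d)$, $L^aL^q$ for $L^a_tL^q_x$, $D=-i\nabla$, $\la x\ra=(1+|x|^2)^{1/2}$ and
\[
\|f\|_\Sigma=\|f\|_2+\|\nabla f\|_2+\|xf\|_2,\qquad \omega(f,g)=\Im\int f\bar g\,dx.
\]
We fix a smooth radial function $0\le\chi\le1$ that equals $1$ for $|x|\le1$ and $0$ for $|x|\ge2$. The symbol
$O(N^{-\infty})$ denotes a quantity that is $O(N^{-m})$ for every $m$.

We regard $F$ as a map of $\R^2$, with differential $F'$. It is the gradient of $|z|^{p+1}/(p+1)$, and
\begin{equation}\label{lip}
|F'(z)-F'(w)|\lesssim(|z|+|w|)^{p-2}|z-w|.
\end{equation}
Set
\[
\I(a,b)=F(a+b)-F(a)-F(b),\qquad G(a,b)=(|a|+|b|)^{p-2}|a||b|.
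\]

\begin{lemma}\label{sum}
For any finite sequence $z_0,z_1,\dots$ of complex numbers,
\[
\Big|F\Big(\sum_kz_k\Big)-\sum_kF(z_k)\Big|\lesssim\sum_{l<k}k^4\,G(z_k,z_l).
\]
\end{lemma}

\begin{proof}
Choose $k$ to maximize $(k+1)^2|z_k|$. Then $\sum_l|z_l|\lesssim(k+1)^2|z_k|$, so
$|F(\sum z_l)-F(z_k)|+\sum_{l\ne k}|F(z_l)|\lesssim(k+1)^4|z_k|^{p-1}\sum_{l\ne k}|z_l|$.
\end{proof}

On a time interval $[0,T]$ with $T\le1$ we use the norm
\[
\|f\|_X=\|f(0)\|_2+\|(i\partial_t+\Delta)f\|_{L^1L^2}.
\]

\begin{lemma}\label{str}
The following estimates hold.
\begin{itemize}
\item[(i)] $\|f\|_{L^\infty L^2}+\|f\|_{L^2L^{2d}}\lesssim\|f\|_X$.
\item[(ii)] If $f$ has frequencies in $B(\xi,m)$ and $g$ has frequencies outside $B(\xi,M)$, with $M\ge4m$, then
$\|fg\|_{L^2L^2}\lesssim m^{(d-1)/2}M^{-1/2}\|f\|_X\|g\|_X$.
\end{itemize}
\end{lemma}

\begin{proof}
For free solutions see \cite{KeT} for (i), and \cite{Bo} and \cite[Section 4]{KV} for (ii). The general case
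follows from Duhamel's formula.
\end{proof}

For $h=(y,\xi)\in\R^{2d}$ let $T_hf(t,x)=e^{i(\xi\cdot x-|\xi|^2t)}f(t,x-y-2t\xi)$. These operators commute with
$i\partial_t+\Delta$ and with $F$. We define
\[
\|f\|_{\mathcal B}=\|f\|_X+\sup_{0<|h|\le1}|h|^{-9/10}\|T_hf-f\|_X.
\]
For $z=(y,\xi)$ and $N\ge1$ we also define the phase space cutoff
\[
\Pi(z,N)=e^{it\Delta}\,Q\,\chi\Big(\frac{x-y}{10N}\Big)\,Q\,e^{-it\Delta},\qquad Q=\chi\Big(\frac{D-\xi}N\Big).
\]
It is self-adjoint, has norm at most $1$ on $L^2$, and commutes with $i\partial_t+\Delta$.

\begin{lemma}\label{cut}
Let $0\le t\le1$ and $x(t)=y+2t\xi$.
\begin{itemize}
\item[(i)] On $\{|x-x(t)|\ge30N\}$, the function $\la x-x(t)\ra\Pi(z,N)f$ is $O(N^{-\infty})\|f\|_2$ in
$L^2\cap L^\infty$. On $\{|x-x(t)|\le N\}$ the same is true of $(Q^2-\Pi(z,N))f$.
\item[(ii)] $\|[T_h,\Pi(z,N)]\|_{L^2\to L^2}\lesssim|h|/N$. In particular $\Pi(z,N)$ is bounded on $\mathcal B$.
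\item[(iii)] Let $\|f\|_{\mathcal B}\le1$ and $R\ge1$. Then $\|f\|_{L^2L^\infty}\lesssim1$, and both
$(1-\chi(D/R))f$ and $(1-\Pi(0,R))f$ are $O(R^{-9/10})$ in $X$. On $\{|x|\ge30R\}$, the function $f$ is
$O(R^{-9/10})$ in $L^\infty L^2$ and $O(R^{-2/5})$ in $L^2L^\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
By non-stationary phase, the kernel of $e^{it\Delta}Q$ decays rapidly for $|x-2t\xi|\ge5N$. This gives (i).
Conjugation by $T_h$ moves the center $z$ by $h$, which gives (ii).

The operators $\chi(D/R)$ and $e^{it\Delta}\chi(x/10R)e^{-it\Delta}$ are averages of the $T_h$ with Schwartz
weights at scale $1/R$. This gives the bounds in $X$. By Lemma \ref{str}(i) and Bernstein's inequality, a function
with frequencies $\lesssim m$ satisfies $\|f\|_{L^2L^\infty}\lesssim m^{1/2}\|f\|_X$. The rest of (iii) follows by
dyadic summation and (i).
\end{proof}

\section{Solutions made of many packets}\label{packets}

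\subsection{The decomposition}
We fix $\kappa=10^{-5}$, $\eta=10^{-4}$ and $\alpha=10^{-3}$. Three more constants are chosen in the following order:
$\delta>0$ is small depending on $d,p,s$; then $\Lambda$ is large; then $V_1$ is large. Put
\[
V_{j+1}=V_j^{1+\kappa},\qquad W_j=V_j^{1-\kappa},\qquad R_j=V_j^{1-4\kappa},\qquad N_j=V_j^{0.99}.
\]
Implicit constants in $\lesssim$ may depend on $\delta$ and $\Lambda$, but not on $V_1$, $j$ or the integer $n$
below. In a statement about packets whose largest level is $j$, the notation $a\lap b$ means
$a\le V_j^{C\delta}b$, where $C$ depends only on $d$ and $p$.

Fix $n\ge2$. There are $2n-1$ packets, labelled $1,2,2',3,3',\dots,n,n'$. Packets $j$ and $j'$ have \emph{level}
$j$. Their frequencies are
\[
\xi_j=V_je_1\ \ (j\text{ odd}),\qquad \xi_j=V_je_2\ \ (j\text{ even}),\qquad \xi_{j'}=\xi_j+W_j(e_1+e_2).
\]
Thus $|\xi_k-\xi_l|\ge W_j$ if $k\ne l$ and $j$ is the larger level. Packet $k$ travels along
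$x_k(t)=y_k+2t\xi_k$, and we measure it by
\[
\|f\|_{\Sigma_k}=\|f\|_2+\|(\nabla-i\xi_k)f\|_2+\|(x-x_k(t))f\|_2.
\]
For $1\le j<n$ we call $\mathcal T_j=\{j,j+1,(j+1)'\}$ a \emph{triple}. We assume the following for $0\le t\le1$.
\begin{itemize}
\item[(H1)] There are times $1>t_0>\dots>t_n=0$ with $t_{j-1}-t_j\ge V_j^{-\delta}$. At time $t_j$ the packets of
$\mathcal T_j$ are at mutual distances $\lap1$.
\item[(H2)] If $k$ has level $j$, then $R_j\le|x_k(t)|\le4V_j$. Two packets that belong to no common triple stay at
distance at least $R_j$, where $j$ is the larger level.
\item[(H3)] If $k$ has level $j$, its datum $\varphi_k$ has frequencies in $B(\xi_k,4N_j)$, and
$\|\varphi_k\|_{\Sigma_k}\lap1$ at $t=0$.
\end{itemize}
The \emph{window} of $\mathcal T_j$ is $I_j=\{|t-t_j|\le V_{j+1}^{-0.99}\}$. By (H1), the packets of $\mathcal T_j$
are at mutual distances at least $R_{j+1}$ during every other window.

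\begin{proposition}\label{dec}
Assume (H1)--(H3). On $[0,1]$, the solution of \eqref{nls} with datum $\sum_k\varphi_k$ has the form
$u=\sum_kv_k+r$, where $\|r\|_{\mathcal B}\le1$ and
\[
(i\partial_t+\Delta)v_k=F(v_k)+f_k,\qquad v_k(0)=\varphi_k.
\]
If $k$ has level $j$, then the following hold.
\begin{itemize}
\item[(a)] $\|v_k\|_{L^\infty\Sigma_k}+\|v_k\|_{L^4L^\infty}\lap1$. For $M\ge1$, on $\{|x-x_k(t)|\ge M\}$ the norm
of $v_k$ is $\lap M^{-1}$ in $L^\infty L^2$ and $\lap M^{-1/2}$ in $L^2L^\infty$.
\item[(b)] $\|f_k\|_{L^1L^2}\le V_j^{-1+2\kappa}$ and $\|f_k\|_{L^1\Sigma_k}\lesssim N_jV_j^{-1+2\kappa}$.
\item[(c)] Outside the windows of the triples containing $k$, $\|f_k\|_{L^1L^2}\le V_{j+1}^{-1-\alpha}$.
\item[(d)] If $j<n$, then $\|f_j-\Pi_j\I(v_j,v_{j+1}+v_{(j+1)'})\|_{L^1(I_j;L^2)}\le V_{j+1}^{-1-\alpha}$.
\end{itemize}
Here $\Pi_k=\Pi((y_k,\xi_k),N_j)$.
\end{proposition}

Let $\Pi=\sum_k\Pi_k$. The summands have disjoint frequency supports, so $\Pi$ has norm at most $1$ on $L^2$. By
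Lemma \ref{cut}(ii), $\|[T_h,\Pi]\|\lesssim|h|$. We define the decomposition through the system
\begin{equation}\label{sys}
\begin{gathered}
(i\partial_t+\Delta)v_k=F(v_k)+\Pi_kg,\qquad(i\partial_t+\Delta)\rho=g,\qquad\rho(0)=0,\\
r=(1-\Pi)\rho,\qquad g=F\Big(\sum_kv_k+r\Big)-\sum_kF(v_k).
\end{gathered}
\end{equation}
Then $\sum v_k+r$ solves \eqref{nls}, and $f_k=\Pi_kg$. By \eqref{lip} and Lemma \ref{str}(i), the usual contraction
argument solves \eqref{sys} locally in $\Sigma$. The solution continues as long as its $L^2L^\infty$ norms are
finite. We may therefore work on an interval $[0,T]$ on which
\begin{equation}\label{boot}
\|\rho\|_{\mathcal B}\le V_1^{-1/30},\qquad\|\Pi_kg\|_{L^1L^2}\le N_j^{-1}\quad\text{for each $k$ of level $j$},
\end{equation}
provided that we improve both bounds by a factor $2$.

\subsection{Almost conservation and bilinear estimates}
Let $\Gamma_k$ stand for the identity or for any component of $\nabla-i\xi_k$ or $x-y_k+2it\nabla$. These operators
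commute with $i\partial_t+\Delta$, and $x-x_k(t)$ is a combination of them with bounded coefficients.

\begin{lemma}\label{one}
Assume \eqref{boot} and let $k$ have level $j$. Then $\|\Gamma_kv_k\|_X\lap1$, and Proposition \ref{dec}(a) holds.
If $M\ge4$ and $f$ has frequencies outside $B(\xi_k,M)$, then
\begin{equation}\label{bil}
\|v_kf\|_{L^2L^2}\lap M^{-1/2}\log M\,\|f\|_X.
\end{equation}
If $M\ge4N_j$, then
\begin{equation}\label{far}
\|\mathbf 1_{|D-\xi_k|\ge M}\,\Gamma_kv_k\|_{L^\infty L^2}\lap M^{-1/2}\log M.
\end{equation}
\end{lemma}

\begin{proof}
By a Galilean transformation we may take $y_k=\xi_k=0$. From \eqref{boot} and Lemma \ref{cut}(i) we get
$\|f_k\|_{L^1\Sigma}\lesssim1$. The mass, energy and variance identities give
\[
\Big|\frac d{dt}\|v_k\|_2\Big|\le\|f_k\|_2,\qquad\Big|\frac d{dt}E(v_k)\Big|\lesssim(1+E(v_k))\|f_k\|_{H^1},
\]
and $\frac d{dt}\|xv_k\|_2\le2\|\nabla v_k\|_2+\|xf_k\|_2$. Hence $K:=1+\|v_k\|_{L^\infty\Sigma}\lap1$.

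Let $\mathcal A$ be the sum of the norms $\|\Gamma_kv_k\|_X$. The inequality
\begin{equation}\label{gn}
\|v\|_\infty\lesssim\|v\|_{2d}^{1/2}\|\nabla v\|_{2d}^{1/2}
\end{equation}
and Lemma \ref{str}(i) give $\|v_k\|_{L^4L^\infty}\lesssim(K\mathcal A)^{1/2}$. The equation then gives
$\mathcal A\lesssim K+K(K\mathcal A)^{(p-1)/2}$. Since $p<3$, we get $\mathcal A\lap1$. The tail bounds in (a) follow
from the bounds on $xv_k$ in $L^\infty L^2\cap L^2L^{2d}$ and from \eqref{gn} applied to $(1-\chi(2x/M))v_k$.

For \eqref{bil}, note that the part of $v_k$ at frequency $m$ has norm $\lap m^{-1}$ in $X$. We use Lemma
\ref{str}(ii) for $m\le M/4$. The remaining part of $v_k$ has norm $\lap M^{-1/2}$ in $L^2L^\infty$.

For \eqref{far}, pair Duhamel's formula for $\Gamma_kv_k$ with a free solution $w$ of mass $1$ with frequencies
outside $B(0,M)$. By their frequency supports, the datum and $f_k$ do not contribute. What is left is bounded by a
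sum of terms $\iint|v_k|^{p-2}|\Gamma_kv_k||v_kw|$, and we apply \eqref{bil}.
\end{proof}

We write $G_{kl}=G(v_k,v_l)$ and $G_{k0}=G(v_k,r)$.

\begin{lemma}\label{two}
Assume \eqref{boot}. Let $k\ne l$ be packets whose larger level is $j$, and let $M\ge0$. Then
\begin{equation}\label{Gkl}
\int_{|x_k(t)-x_l(t)|\ge M}\|G_{kl}(t)\|_2\,dt\lap W_j^{-1}\la M\ra^{-1/6}.
\end{equation}
If $k$ has level $j$, then
\begin{equation}\label{Gk0}
\|G_{k0}\|_{L^1L^2}\le V_j^{-1.3},
\end{equation}
and for $|h|\le1$,
\begin{equation}\label{Dr}
\|v_k(T_hr-r)\|_{L^2L^2}\lap N_j^{-1/2}|h|^{9/10}+|h|.
\end{equation}
\end{lemma}

\begin{proof}
Split $\Gamma_kv_k$ according to whether $|\xi-\xi_k|\le|\xi_k-\xi_l|/3$. For the near part use \eqref{bil} for
$v_l$. For the far part use \eqref{far} and $v_l\in L^2L^\infty$. This gives
$\|v_l\Gamma_kv_k\|_{L^2L^2}\lap W_j^{-1/2}$, and the same holds with $k$ and $l$ exchanged. So $P=|v_k||v_l|$
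satisfies
\[
\|\la x_k(t)-x_l(t)\ra P\|_{L^2L^2}+\|P\|_{L^2H^1}\lap W_j^{-1/2}.
\]
We place $(|v_k|+|v_l|)^{p-2}$ in $L^{6/(p-2)}_x$ and use the Gagliardo--Nirenberg inequality. Since
$d(p-2)/6\le1/3$, we get $\|G_{kl}\|_2\lap\|P\|_2^{2/3}\|P\|_{H^1}^{1/3}$. Hence
$\|\la x_k-x_l\ra^{2/3}G_{kl}\|_{L^2L^2}\lap W_j^{-1/2}$. The relative speed is at least $W_j$, so \eqref{Gkl} follows
from the Cauchy--Schwarz inequality in time.

Next let $\Pi_k^\flat=\Pi((y_k,\xi_k),N_j/100)$, with frequency cutoff $Q$. Write
$f=(1-Q^2)f+(Q^2-\Pi^\flat_k)f+\Pi_k^\flat f$. We apply \eqref{bil} to the first term. We apply Lemma \ref{cut}(i) and
the tail bound for $v_k$ to the second. This gives
\begin{equation}\label{hole}
\|v_kf\|_{L^2L^2}\lap N_j^{-1/2}\|f\|_X+\|\Pi_k^\flat f\|_{L^\infty L^2}.
\end{equation}
The supports of the cutoffs give $\Pi_k^\flat(1-\Pi)=O(N_j^{-\infty})$ on $L^2$. Also,
$T_hr-r=(1-\Pi)(T_h\rho-\rho)+O(|h|)$ in $X$. Thus \eqref{Dr} follows from \eqref{hole}.

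Finally, write $r=r'+r''$ with $r'=\Pi(0,R_j/100)r$. Since $\Pi_k^\flat r'=0$, \eqref{hole} and Lemma \ref{cut}(iii)
give $\|v_kr''\|_{L^2L^2}\lap N_j^{-1/2}R_j^{-9/10}$. The function $r'$ is $O(R_j^{-\infty})$ for $|x|\ge R_j/2$. For
$|x|\le R_j/2$, (H2) gives $|v_k|\lesssim R_j^{-1}\sum|\Gamma_kv_k|$. We split $\Gamma_kv_k$ at
$|\xi-\xi_k|=V_j/3$. Lemma \ref{str}(ii) and \eqref{far} give
\[
\|r'\Gamma_kv_k\|_{L^2L^2}\lap V_j^{-1/2}\sum_{1\le m\le R_j\text{ dyadic}}m^{1/10}\lesssim V_j^{-2/5}.
\]
So $\|v_kr\|_{L^2L^2}\le V_j^{-1.39}$. Since $(|v_k|+|r|)^{p-2}$ has norm $\lap1$ in $L^2L^\infty$, \eqref{Gk0}
follows.
\end{proof}

\subsection{Proof of Proposition \ref{dec}}
We order the packets by level, with $r$ in position $0$. Lemma \ref{sum} bounds $|g|$ by $|r|^p$ plus a sum of the
$G_{kl}$ and $G_{k0}$. The coefficients are powers of the larger level, which are harmless.

\medskip
\noindent\textbf{Step 1: the bound on $\rho$.} Lemmas \ref{cut}(iii) and \ref{two} give
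$\|g\|_{L^1L^2}\lesssim\|\rho\|_{\mathcal B}^p+V_1^{-1/2}$. Fix $0<|h|\le1$. Call a packet of level $j$ \emph{low} if
$V_j<|h|^{-1}$, and let $g^{\rm lo}$ be defined like $g$ using only $r$ and the low packets. Then $g-g^{\rm lo}$ is
bounded by terms $G_{kl}$ in which some packet is not low. By Lemma \ref{two},
\[
\|g-g^{\rm lo}\|_{L^1L^2}\lesssim\max(V_1,|h|^{-1})^{-1+2\kappa}\le V_1^{-1/20}|h|^{9/10}.
\]
If $k$ has level $j$, then (a) and (H2) give a constant $|\vartheta_k|\lesssim|h|V_j$ such that
$\|T_hv_k-e^{i\vartheta_k}v_k\|_{L^\infty L^2}\lap|h|$. We pass from $T_hg^{\rm lo}$ to $g^{\rm lo}$ in three moves, and
estimate the cost of each in $L^1L^2$.
\begin{itemize}
\item[(1)] We replace each $T_hv_k$ by $e^{i\vartheta_k}v_k$. This costs at most $|h|^{1-\kappa}$.
\item[(2)] We replace $T_hr$ by $r$. By \eqref{Dr}, this costs
$O\big((\|\rho\|_{\mathcal B}^p+V_1^{-1/3})|h|^{9/10}\big)$ plus at most $|h|^{1-\kappa}$.
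\item[(3)] We move the phases $\vartheta_k$ to zero. By \eqref{lip}, the derivative with respect to $\vartheta_k$ is
bounded by $\sum_{l\ne k}G_{kl}$, including $l=0$, times a power of the number of low packets. By Lemma \ref{two},
this costs at most $|h|^{1-4\kappa}$.
\end{itemize}
The terms $|h|^{1-\kappa}$ and $|h|^{1-4\kappa}$ occur only if there is a low packet, that is, if $|h|<V_1^{-1}$. We
conclude that $\|\rho\|_{\mathcal B}\lesssim\|\rho\|_{\mathcal B}^p+V_1^{-1/20}$. This improves the first bound in
\eqref{boot}.

\medskip
\noindent\textbf{Step 2: the bound on $f_k$.} Let $k$ have level $j$. By Lemma \ref{cut}(i), it suffices to
estimate $g$ in $L^1L^2$ on the tube $\{|x-x_k(t)|\le30N_j\}$. There are four kinds of terms.
\begin{itemize}
\item[(1)] \emph{$|r|^p$, and terms involving only $r$ and levels at most $j-2$.} On the tube both factors are
tails. By (a) and Lemma \ref{cut}(iii), these terms are $\lap R_j^{-9/10}R_j^{-2/5}$.
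\item[(2)] \emph{Terms whose larger level is $i\ge j-1$, omitting the window if both packets lie in one triple.}
Here $|x_l-x_m|\ge V_i^{0.01-\kappa}$ for a term $G_{lm}$. By \eqref{Gkl} and \eqref{Gk0}, each term is at most
$V_i^{-1.0016}$.
\item[(3)] \emph{Pairs in a triple $\mathcal T_i\not\ni k$, during $I_i$.} Both packets are at distance at least
$R_{\max(i,j)}$ from $x_k$. By (a), the term is at most $R_{\max(i,j)}^{-1.4}$.
\item[(4)] \emph{Pairs in a triple containing $k$, during its window.} By \eqref{Gkl}, these terms are
$\lap W_j^{-1}$.
\end{itemize}
The terms (1)--(3) add up to at most $\frac12V_{j+1}^{-1-\alpha}$. This proves (b) and (c), and it improves the
second bound in \eqref{boot}. Hence $T=1$.

\medskip
\noindent\textbf{Step 3: the window.} Apply Lemma \ref{sum} with the sum over $\mathcal T_j$ treated as a single
term. On $I_j$ we get
\[
g=\I(v_j,v_{j+1}+v_{(j+1)'})+\I(v_{j+1},v_{(j+1)'})+\text{terms of the kinds (1)--(3)}.
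\]
Let $\nu=e_1-e_2$, so that $\nu\cdot\xi_{j+1}=\nu\cdot\xi_{(j+1)'}$. By (a) and the gauge covariance of $F$,
\[
\|\nu\cdot(\nabla-i\xi_{j+1})\,\I(v_{j+1},v_{(j+1)'})\|_{L^1(I_j;L^2)}\lap|I_j|^{1/2}.
\]
On the frequency support of $\Pi_j$ we have $|\nu\cdot(\xi-\xi_{j+1})|\ge V_{j+1}/2$. So
$\Pi_j\I(v_{j+1},v_{(j+1)'})$ is at most $V_{j+1}^{-1.4}$ in $L^1(I_j;L^2)$, and (d) follows. \qed

\section{An unstable packet}\label{unstable}

\subsection{Periodic wave trains}
We begin with a family of exact solutions that depend only on $t$ and $x_1$.

\begin{lemma}\label{train}
There are $m_0\in(0,1]$ and functions $Z_m(t,x)=e^{-i\mu_mt}P_m(x_1-c_mt)$, depending smoothly on $m\in[0,m_0]$,
that solve $i\partial_tZ+\Delta Z=mF(Z)$. Here $P_m$ is smooth and $2\pi$-periodic, and $\frac12\le|P_m|\le\frac32$.
The linearized equation
\begin{equation}\label{linZ}
i\partial_tw+\Delta w=mF'(Z_m)w
\end{equation}
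has the following properties.
\begin{itemize}
\item[(i)] On $2\pi$-periodic functions of $x_1$, its propagator is $O(\la t\ra)$ in $H^k(\mathbb T)$ for each odd
$k\ge1$, uniformly in $m$.
\item[(ii)] Let $S_m(t,t')$ be its propagator on $L^2(\R^d)$. There is $\gamma_0>0$ such that
$\|S_{m_0}(t,0)\|\ge e^{\gamma_0t}$ for all $t\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
We must solve $\mu P-icP'+P''=mF(P)$. We look for $P=a_0+a_1e^{i\theta}+P^\perp$ with real Fourier coefficients,
where $P^\perp$ has no modes $0$ and $1$. For $m=0$ we have the solution $(\mu,c,P^\perp)=(0,1,0)$. The
linearization in $(\mu,c,P^\perp)$ is invertible if $a_0a_1\ne0$, because $n-n^2\ne0$ for integers $n\ne0,1$. The
implicit function theorem gives a smooth family of solutions for small $m$ and for $(a_0,a_1)$ near $(1,a_*)$, where
$a_*>0$ is a small fixed number. We let $P_m$ correspond to $(1,a_*)$.

In the frame that moves and rotates with $Z_m$, equation \eqref{linZ} for functions of $x_1$ reads
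$i\partial_tw=\mathcal Lw$, where
\[
\mathcal L=-\partial_\theta^2+ic_m\partial_\theta-\m\!u_m+mF'(P_m).
\]
Differentiating the family with respect to the phase, the position, $a_0$ and $a_1$, we find an invariant space of
real dimension four on which solutions grow at most linearly. It is $O(m)$-close to the complex span of $1$ and
$e^{i\theta}$. Its symplectic complement is invariant too. There the conserved form $\Re\int\bar w\,\mathcal Lw$ is
equivalent to $\|w\|_{H^1}^2$ for small $m$, since $n^2-n\ge2$ for $n\ne0,1$. This proves (i) for $k=1$. Larger $k$
are obtained by applying powers of $i\mathcal L$.

For (ii), take $w=f(t,\theta)\cos(\zeta x_2)$, with $f(t,\theta+2\pi)=-f(t,\theta)$ and $\zeta^2=\frac14+m\nu$. Then
$i\partial_tf=(\mathcal L+\zeta^2)f$. For $m=0$ the symbol is $(n-\frac12)^2$, $n\in\frac12+\mathbb Z$. So zero is an
isolated semisimple eigenvalue, with eigenfunctions $ze^{i\theta/2}$, $z\in\mathbb C$. To first order in $m$, the
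equation on this eigenspace is
\[
i\dot z=m\big((\nu-\nu_0)z+b\bar z\big).
\]
Here $\nu_0$ is real, and $b$ is the coefficient of $e^{i\theta}$ in $\frac{p-1}2|P_0|^{p-3}P_0^2$. Thus
$b=\frac{p^2-1}4a_*+O(a_*^2)\ne0$. Take $\nu=\nu_0$. By analytic perturbation theory \cite[Chapter VII]{Ka}, the
generator has a real eigenvalue $m|b|+O(m^2)$. We multiply the corresponding solution, which is smooth and bounded
in $x$, by $\chi(x/R)$ and let $R\to\infty$. This gives (ii).
\end{proof}

The norm of $S_m(t,t')$ depends only on $t-t'$. Since $S_m$ preserves $\omega$, it depends only on $|t-t'|$. By
submultiplicativity,
\begin{equation}\label{gamma}
\gamma:=\lim_{t\to\infty}\frac1t\log\sup_{0\le m\le m_0}\|S_m(t,0)\|
=\inf_{t>0}\frac1t\log\sup_{0\le m\le m_0}\|S_m(t,0)\|\in[\gamma_0,\infty).
\end{equation}

\subsection{Localization}
Given a function $U$, we write $S(t,t')$ for the propagator of
\begin{equation}\label{lin}
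i\partial_tw+\Delta w=F'(U)w=|U|^{p-1}w+(p-1)|U|^{p-3}U\Re(\bar Uw).
\end{equation}
It preserves $\omega$, and every solution satisfies
\begin{equation}\label{mass}
\Big|\frac d{dt}\|w\|_2\Big|\le(p-1)\big\||U|^{p-2}\Re(\bar Uw)\big\|_2.
\end{equation}

\begin{proposition}\label{amp}
Let $A,J\ge1$, let $L$ be sufficiently large, and let $\log L\le\tau\le A\log L$. There is a smooth function $U$ on
$\{|t|\le A\log L\}\times\R^d$ with the following properties.
\begin{itemize}
\item[(i)] $0<|U|\le2\la x/L\ra^{-10}$, $|\partial_{t,x}^\beta U|\lesssim_\beta|U|$, and
$\|i\partial_tU+\Delta U-F(U)\|_\Sigma\le L^{-J}$.
\item[(ii)] $\|S(t,t')\|_{L^2\to L^2}\le L^{1/100}e^{\gamma|t-t'|}$.
\item[(iii)] A solution of \eqref{lin} on an interval containing $t'$ satisfies
\[
\sup_t\|w(t)\|_\Sigma\le L^2\big(\sup_t\|w(t)\|_2+\|w(t')\|_\Sigma\big).
\]
\item[(iv)] There are $\tau'\in[0,\tau]$ and a solution $\psi$ of \eqref{lin} such that
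\[
\|\psi(\tau')\|_2\le1,\qquad\|\psi(0)\|_{H^3}\le Le^{\gamma\tau},\qquad
\|\Re(\bar U\psi)(0)\|_2\ge L^{-1}e^{\gamma\tau}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
We work on $|t|\le2A\log L$ and translate time at the end. By \eqref{gamma} we can fix $m\in(0,m_0]$ with
$\|S_m(0,\tau)\|\ge\frac12e^{\gamma\tau}$.

\medskip
\noindent\textbf{Step 1: construction.} Let $\Phi(y)=m^{1/(p-1)}\la y\ra^{-10}$ and $m(y)=\Phi(y)^{p-1}$. We look for
$U=\Phi(y)Z(t,y,\theta)$ with $y=x/L$ and $\theta=x_1$, where $Z$ is periodic in $\theta$. The equation becomes
\[
i\partial_tZ+\partial_\theta^2Z-m(y)F(Z)=-\frac2{L\Phi}\partial_{y_1}(\Phi\,\partial_\theta Z)
-\frac1{L^2\Phi}\Delta_y(\Phi Z).
\]
We take $Z=\sum_{i\le J+10}L^{-i}Z^i$ with $Z^0=Z_{m(y)}$. Since $|Z^0|\ge\frac12$, we can expand $F$ to any order.
For $i\ge1$ and fixed $y$, the function $Z^i$ solves the periodic equation \eqref{linZ} with zero datum and a source
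determined by the previous terms. The same is true of its derivatives in $y$. All derivatives of $\Phi$ are
$O(\Phi)$, and all derivatives of $m(y)$ are bounded. By Lemma \ref{train}(i) and induction, every derivative of
every $Z^i$ is bounded by a power of $\la t\ra$. This proves (i).

The quantity $\|\nabla w\|_2^2+\Re\int\bar wF'(U)w$ has time derivative $O(\|w\|_2^2)$. Moreover,
$|\frac d{dt}\|xw\|_2|\lesssim\|\nabla w\|_2+L\|w\|_2$. These two facts give (iii).

\medskip
\noindent\textbf{Step 2: high frequencies.} Write $F'(U)w=aw+b\bar w$, where $a$ is real. Both coefficients have
bounded derivatives. Let $N=L^{1/4}$ and $P_>=1-\chi(D/N)$. Let $w$ solve $i\partial_tw+\Delta w=aw$ with
$\|w\|_2=1$. Then
\[
P_>w+b\,\overline{(2\Delta)^{-1}P_>w}
\]
solves \eqref{lin} up to an error $O(N^{-1})$ in $L^2$. Therefore
\begin{equation}\label{high}
\|S(t,t')P_>\|\lesssim1+N^{-1}\|S(t,t')\|+N^{-1}\Big|\int_{t'}^t\|S(t,t'')\|\,dt''\Big|.
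\end{equation}
The same holds for $S_m$.

\medskip
\noindent\textbf{Step 3: the upper bound.} Take a partition of unity $\sum_z\chi_z^2=1$ at scale $L^{1/2}$, with
centers $z\in(2\pi\mathbb Z)^d$. On the support of $\chi_z$ we have
\begin{equation}\label{freeze}
F'(U)=m(z/L)F'(Z_{m(z/L)})+O(L^{-1/3}).
\end{equation}
So if $w$ solves \eqref{lin}, then $\chi_zw$ solves \eqref{linZ} with parameter $m(z/L)$, up to an error
$O(L^{-1/3}(|w|+|\nabla w|))$ on that support. We apply this to data $\chi(D/N)f$, sum in $\ell^2_z$, and use
\eqref{high} for $P_>f$. For fixed $\tau_0$ and large $L$ we obtain
\[
\|S(t\pm\tau_0,t)\|\le C\Big(1+\sup_{m'}\|S_{m'}(\tau_0,0)\|\Big),
\]
with $C$ independent of $\tau_0$. Let $\gamma'=\gamma+1/(1000A)$. By \eqref{gamma}, the right side is at most
$e^{\gamma'\tau_0}$ for a suitable $\tau_0$. Iterating, we get
\begin{equation}\label{upper}
\|S(t,t')\|+\|S_m(t,t')\|\lesssim e^{\gamma'|t-t'|},
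\end{equation}
which gives (ii). We differentiate the equations and use Duhamel's formula. For either propagator and $k\le3$, data
$\chi(D/N)f$ at time $\tau$ with $\|f\|_2\le1$ produce solutions satisfying
\begin{equation}\label{tame}
\|w(t)\|_{H^k}\lesssim N^ke^{\gamma'(\tau-t)},\qquad0\le t\le\tau.
\end{equation}

\medskip
\noindent\textbf{Step 4: the lower bound.} By \eqref{high} and \eqref{upper},
$\|S_m(0,\tau)P_>\|\ll e^{\gamma\tau}$. So \eqref{linZ} has a solution $w$ as in \eqref{tame} with
$\|w(0)\|_2\gtrsim e^{\gamma\tau}$. Since $Z_m$ is periodic, \eqref{freeze} at the origin shows that each
$(\chi_zw)(\cdot+z)$ solves \eqref{lin} with an error of the same form as before. Summing in $\ell^2_z$, we find
\[
e^{\gamma\tau}\lesssim\|S(0,\tau)\|+L^{-1/3}N\tau e^{\gamma'\tau}.
\]
The last term is $o(e^{\gamma\tau})$, so $\|S(0,\tau)\|\gtrsim e^{\gamma\tau}$. Using \eqref{high} again, we obtain a
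solution $\psi$ of \eqref{lin} as in \eqref{tame}, with $\|\psi(\tau)\|_2\le1$ and
$\|\psi(0)\|_2\gtrsim e^{\gamma\tau}$. By \eqref{mass}, there is a time in $[0,\tau]$ at which
$\|\Re(\bar U\psi)\|_2\gtrsim e^{\gamma\tau}/\tau$. We translate this time to $0$ and get (iv).
\end{proof}

\begin{lemma}\label{stab}
Let $U$ be as above, and let $v=U+e$ solve $(i\partial_t+\Delta)v=F(v)+f$ on a subinterval $[t',t'']$. Let
$e_{\rm lin}$ solve \eqref{lin} with datum $e(t')$ and source $\tilde f=f-(i\partial_tU+\Delta U-F(U))$. Suppose that
for some $\sigma\le L^{-10}$ and $b(t)=b_0e^{\gamma t}$,
\[
\|e_{\rm lin}(t)\|_2\le b(t)\le\sigma,\qquad\|e_{\rm lin}(t)\|_\Sigma\le\sigma,\qquad\|\tilde f\|_{L^1\Sigma}\le\sigma.
\]
Then $\|(e-e_{\rm lin})(t)\|_2\le L\sigma b(t)$ and $\|(e-e_{\rm lin})(t)\|_\Sigma\le L^4\sigma^2$.
\end{lemma}

\begin{proof}
Let $\mathcal N=F(U+e)-F(U)-F'(U)e$. We treat the regions $|e|\le|U|/2$ and $|e|>|U|/2$ separately and use
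$|\nabla U|\lesssim|U|$. This gives
\[
|\mathcal N|\lesssim(|e|+|e|^{p-1})|e|,\qquad|\nabla\mathcal N|\lesssim(|e|+|e|^{p-1})(|e|+|\nabla e|).
\]
Assume, as a bootstrap hypothesis, that $\|e\|_2\le2b$ and $\|e\|_\Sigma\le2\sigma$. Lemma \ref{str}(i) and \eqref{gn}
give $\|e\|_{L^2L^\infty}\lesssim\sigma$ on unit time intervals. On such intervals, $\mathcal N$ is therefore
$O(\sigma b)$ in $L^1L^2$ and $O(\sigma^2)$ in $L^1\Sigma$. Duhamel's formula and Proposition \ref{amp}(ii), (iii)
give the stated bounds, and these close the bootstrap.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

Set
\[
\lambda_j=\Lambda^{j-1}\log V_1,\qquad L_j=V_j^\delta,\qquad\sigma_j=V_j^{-\eta}.
\]
Note that $\lambda_j$ is bounded by a fixed power of $\log V_j$, so its powers are $\lap1$. The \emph{frame of level
$j$} is obtained as follows: a Galilean transformation brings packet $j$ to rest at the origin, we rescale space by
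$\lambda_j$ and time by $\lambda_j^2$, and we move $t_j$ to $0$. In this frame, packet $j$ will be close to a rotated
copy $U_j$ of a function given by Proposition \ref{amp} with $L=L_j$, $A=2/(\gamma\delta)$ and $J=10/\delta$.

\subsection{The effect of a collision}
We work in the frame of level $j$, and write $V=V_{j+1}$, $L=L_j$, $U=U_j$ and $a=U(0)$. We keep the name $\Pi_j$ for
the transformed cutoff. The window is $[-h,h]$, with $h=\lambda_j^2V^{-0.99}$. The two incoming packets have
frequencies
\[
\Xi=\lambda_j^{-1}(\xi_{j+1}-\xi_j),\qquad\Xi'=\Xi+\lambda_j^{-1}W_{j+1}(e_1+e_2).
\]
For a profile $b$, put $b^\Xi(t,x)=e^{i(\Xi\cdot x-|\Xi|^2t)}b(x-2t\Xi)$. Given $\ell$ with $|\ell|\le1$ and
$\|\ell\|_\Sigma\lap1$, define
\[
\K(b)=-i\int_{-h}^he^{-it\Delta}\,\Pi_j\,\I(a,b^\Xi+\ell^{\Xi'})\,dt.
\]
By the Cauchy--Schwarz inequality in $t$ with the weight $\la t\Xi\ra^{2/3}$, for any function $g$ we have
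\begin{equation}\label{pass}
\int_\R\|\la x/L\ra^{-5}g(x-2t\Xi)\|_2\,dt\lap V^{-1}\|\la x\ra^{2/3}g\|_2
\le V^{-1}\|\la x\ra g_1\|_2^{2/3}\|g_2\|_6
\end{equation}
whenever $|g|\le|g_1|^{2/3}|g_2|$. By \eqref{lip}, $|\partial_b\I(a,b)|\lesssim|a|(1+|b|)^{p-2}$. Together with
\eqref{pass} and the Sobolev embedding, this shows that for $\|b\|_\Sigma,\|b'\|_\Sigma\lap1$,
\begin{equation}\label{Klip}
\|\K(b)\|_2\lap V^{-1},\qquad\|\K(b)-\K(b')\|_2\lap V^{-1}\|b-b'\|_\Sigma.
\end{equation}
Because of $\Pi_j$, the same bounds hold in $\Sigma$ with an extra factor $N_j$.

We also need the averaged potential
\[
H(|a|^2,|b|^2,|c|^2)=\frac1{4\pi^2(p+1)}\int_0^{2\pi}\!\!\int_0^{2\pi}
|a+e^{i\vartheta}b+e^{i\vartheta'}c|^{p+1}\,d\vartheta\,d\vartheta'.
\]
It is a smooth homogeneous function where $|a|+|c|<|b|$. The mean of a smooth function $f$ over a circle of radius
$r$ is $f+\frac14r^2\Delta f+O(r^4)$. Therefore
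\[
\partial_1\partial_2\partial_3H(0,\beta,0)=\frac{(p+1)(p-1)^2(p-3)}{32}\,\beta^{(p-5)/2}\ne0.
\]
We fix $M_0\ge6$ so that $\partial_1\partial_2\partial_3H(\beta',\beta,0)\ne0$ for $\beta'\le4$ and $\beta\ge M_0^2$.

Call a pair $(B,Y)$ \emph{admissible} if $|B|+|\nabla B|\lesssim1$ and $\|B\|_\Sigma\lap1$, and if $y:=\|Y\|_2$
satisfies
\begin{equation}\label{adm}
V^{-2\eta}\le y\le V^{-\eta/2},\qquad\|Y\|_\Sigma\le V^{3\delta}y,\qquad
\|\mathbf 1_{|B|\ge2M_0}\Re(\bar BY)\|_2\gtrsim y.
\end{equation}

\begin{lemma}\label{couple}
There is $C_1=C_1(d,p)$ with the following property. Let $(B,Y)$ be admissible, and let $U,\psi,\tau$ be as in
Proposition \ref{amp}. One can rotate $(U,\psi)$, translate $(B,Y)$ by a vector of length $\lap1$, and choose $\ell$,
so that $\Theta=\K(B+Y)-\K(B)$ satisfies
\[
\|\Theta\|_2\le V^{-1+C_1\delta}y,\qquad|\omega(\Theta,\psi(0))|\ge V^{-1-C_1\delta}e^{\gamma\tau}y.
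\]
Either $\ell=0$, or $\ell=\epsilon\,\zeta((x-x_*)/\epsilon)$. Here $\zeta$ is a fixed bump function, $|x_*|\lap1$,
and $V^{-C_1\delta}\le\epsilon\le V^{-\delta}$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{Klip}. Write $\psi=\psi(0)$. Let $\zeta$ be smooth, real, even and supported in
the unit ball, with $\int\zeta^2=1$. Let $\epsilon=V^{-C'\delta}$, where $C'=C'(d,p)$ is large. In Step 1 and in
\eqref{mainterm} the exponents hidden in $\lap$ do not depend on $C'$.

\medskip
\noindent\textbf{Step 1: a point and a line.} Let $\varrho=\Re(\bar BY)$ and
$\varrho_\epsilon=\varrho*\epsilon^{-d}\zeta^2(\cdot/\epsilon)$. Then $\|\varrho-\varrho_\epsilon\|_2\lap\epsilon y$. The
set $\{|B|\ge2M_0\}$ has measure $\lap1$ and lies in a ball of radius $\lap1$. By \eqref{adm}, it contains a point
$x_*$ with $|\varrho_\epsilon(x_*)|\gap y$. Put
\[
\Psi=\partial_1\partial_2\partial_3H(|a|^2,|B(x_*)|^2,0)\,\Re(\bar a\psi).
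\]
By Proposition \ref{amp}, $\|\Psi\|_2\gap e^{\gamma\tau}$ and
$|\Psi|+|\nabla\Psi|\lap e^{\gamma\tau}\la x/L\ra^{-10}$. Hence $|\hat\Psi(\xi)|\gap e^{\gamma\tau}$ for some $\xi$. We
write $\hat\Psi(\xi)$ as an integral over lines parallel to a direction orthogonal to $\xi$. We find a line
$\mathfrak l$ at distance $\lap1$ from the origin such that $|\int_{\mathfrak l}\Psi|\gap e^{\gamma\tau}$.

Rotate $(U,\psi)$ so that $\mathfrak l$ is parallel to $\Xi$. Translate $(B,Y)$ so that $x_*\in\mathfrak l$ and
$|x_*|\lap1$. Let $\ell=\epsilon\zeta((x-x_*)/\epsilon)$.

\medskip
\noindent\textbf{Step 2: linearization.} Call an error \emph{negligible} if it is $O(V^{-1-c}e^{\gamma\tau}y)$ for an
absolute constant $c>0$. In $\omega(\Theta,\psi)$ we replace $\Pi_je^{it\Delta}\psi$ by $\psi$. On $\{|x|\le N_j\}$
the difference has $L^2$ norm $\lap(N_j^{-1}+h^{1/2})e^{\gamma\tau}$, and elsewhere $a$ is $O(V^{-9})$. By
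\eqref{pass}, the error is negligible.

Next we linearize in $Y$. By \eqref{lip}, the remainder is bounded by
\[
\min(|a|,|Y^\Xi|)\,|Y^\Xi|\,(1+|Y^\Xi|)^{p-2}\le|a|^{3/4}|Y^\Xi|^{5/4}(1+|Y^\Xi|)^{p-2}.
\]
By \eqref{pass} it gains a factor $y^{1/4}$, so it is negligible. Up to a negligible error,
$-\omega(\Theta,\psi)$ is thus equal to
\[
\mathcal P(\ell)=\Re\int_{-h}^h\!\int\bar\psi\,\big[F'(a+B^\Xi+\ell^{\Xi'})-F'(B^\Xi+\ell^{\Xi'})\big]Y^\Xi\,dx\,dt.
\]
The same holds with $\ell$ replaced by $0$.

\medskip
\noindent\textbf{Step 3: averaging.} The integrand of $\mathcal P(\ell)-\mathcal P(0)$ lives on the support of
$\ell^{\Xi'}$. Times $|t|\ge V^{-1+\kappa/4}$ are negligible, by the decay of $a$. For the other times,
$|t||\Xi-\Xi'|\lap V^{-3\kappa/4}$, so we can replace $\ell(x-2t\Xi')$ by $\ell(x-2t\Xi)$ at a negligible cost. Then
$|B^\Xi|\ge M_0$ on the support, and $F$ is smooth there.

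The integrand is now a smooth periodic function of the two phases $\Xi\cdot x-|\Xi|^2t$ and
$\Xi'\cdot x-|\Xi'|^2t$. Each non-zero harmonic oscillates in $x$ with frequency $\gap W_{j+1}$. One integration by
parts shows that these harmonics are negligible. The mean of the term with $F'(a+\cdots)$ is
\[
4\,\partial_1\partial_2H(|a|^2,|B|^2,|\ell|^2)\,\Re(\bar a\psi)\,\varrho,
\]
where $B$, $\ell$ and $\varrho$ are evaluated at $x-2t\Xi$. The mean of the other term is zero, since it is the same
expression with $a=0$.

We expand in $|\ell|^2$, and freeze $|B|$ and $\Psi$ across the ball $B(x_*,\epsilon)$. The mean of $|\varrho|$ over
this ball is $\lesssim\epsilon^{-1/2}\|\varrho\|_6\lap\epsilon^{-1/2}y$. Up to a negligible error we obtain
\begin{equation}\label{mainterm}
\mathcal P(\ell)-\mathcal P(0)=\frac{2\epsilon^{d+2}}{|\Xi|}\Big(\varrho_\epsilon(x_*)\int_{\mathfrak l}\Psi
+\mathcal E\Big),\qquad|\mathcal E|\lap\epsilon^{1/2}e^{\gamma\tau}y.
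\end{equation}
By Step 1, the first term dominates if $C'$ is large. If $\delta$ is small, it also dominates the negligible errors.
So one of $|\mathcal P(\ell)|$ and $|\mathcal P(0)|$ is $\gap V^{-1}e^{\gamma\tau}y$, and we keep the corresponding
choice of $\ell$.
\end{proof}

\subsection{Construction of the data}
Fix $c_0>0$ with $(p-1)c_0^{p-1}\le\gamma/4$, and take $\Lambda$ so large that $\Lambda^{2/(p-1)}c_0\ge2M_0$. Fix $n$.
We make our choices for $j=n,n-1,\dots,1$, starting from $t_n=0$.

At step $j$ we are given $t_j$ and an admissible pair $(B,Y)$ in the frame of level $j$. For $j=n$ we take
$B=4M_0\la x\ra^{-10}$ and $Y=\sigma_{n+1}B/\|B\|_2$. This pair corresponds to no packet and only starts the
recursion. With $V=V_{j+1}$ and $y=\|Y\|_2$, define $\tau$ by
\begin{equation}\label{tau}
e^{\gamma\tau}=\sigma_jV^{1+C_1\delta}y^{-1}.
\end{equation}
By \eqref{adm}, $\log L_j\le\tau\le A\log L_j$. Proposition \ref{amp} and Lemma \ref{couple} provide $U_j$, a
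translate of $(B,Y)$ that we call $(B_j,Y^j)$, a profile $\ell_j$, the map $\K_j$, and the function
$\Theta_j=\K_j(B_j+Y^j)-\K_j(B_j)$.

Let $w(t)=S(t,0)\Theta_j$. Since $\omega(w,\psi)$ is constant, we have $\|w(\tau')\|_2\ge\sigma_j$. By Proposition
\ref{amp}(ii), $\|w(t)\|_2\lap\sigma_je^{-\gamma(\tau'-t)}$ on $[0,\tau']$. Let $\tau_j$ be a point of $[0,\tau']$ at
which $e^{-\gamma t/2}\|w(t)\|_2$ is maximal, and set
\[
Y_j=w(\tau_j),\qquad t_{j-1}=t_j+\lambda_j^{-2}\tau_j.
\]
The two bounds on $w$ give $e^{\gamma(\tau'-\tau_j)/2}\lap1$. Hence
\begin{equation}\label{size}
\sigma_j\lap\|Y_j\|_2\lap\sigma_j.
\end{equation}
In particular $\tau_j\ge1$, because $\|\Theta_j\|_2\le V^{-1}$.

By maximality, $\|w(t)\|_2\le\|Y_j\|_2$ for $t\le\tau_j$. Since $\|\Theta_j\|_\Sigma\le V^{-0.009}$, Proposition
\ref{amp}(iii) gives $\|Y_j\|_\Sigma\le2L_j^2\|Y_j\|_2$. Maximality also gives
$\frac d{dt}\|w\|_2\ge\frac\gamma2\|w\|_2$ at $\tau_j$. By \eqref{mass} and the choice of $c_0$,
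\[
\|\mathbf 1_{|U_j(\tau_j)|\ge c_0}\Re(\overline{U_j(\tau_j)}\,Y_j)\|_2\gtrsim\|Y_j\|_2.
\]
Therefore the pair
\[
\Lambda^{2/(p-1)}\big(U_j(\tau_j,\Lambda x),\,Y_j(\Lambda x)\big)
\]
is admissible in the frame of level $j-1$, and the recursion continues. The constants in \eqref{adm} and
\eqref{size} are the same at every step.

Since $\tau_i\le A\log L_i$, we have
\begin{equation}\label{times}
t_{j-1}\lesssim\lambda_j^{-2}\log V_j,\qquad T_j:=\lambda_j^2t_j\le\frac\delta{2\gamma}\log V_j,
\end{equation}
the second bound because $\Lambda$ is large. In the frame of level $j$, the initial time is $-T_j$.

\medskip
\noindent\textbf{Trajectories.} We set $x_1(t)=W_1e_2+2(t-t_0)\xi_1$. For $j=1,\dots,n-1$ we choose the position and
the constant phase of the frame of level $j+1$ so that, at time $t_j$ and in the frame of level $j$, the profile
$U_{j+1}(\tau_{j+1})$ becomes $e^{i\Xi\cdot x}B_j$. We let $x_{(j+1)'}$ pass through the point $x_*$ of Lemma
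\ref{couple} at that time. Then (H1) holds.

Let us check (H2). The upper bound on $|x_k|$ follows by induction. Consider a packet of level $j\ge2$. Its
coordinate in the direction of $\xi_{j-1}$ equals
\[
-2V_{j-1}(t_{j-2}-t_{j-1})+O(V_{j-1}^{1/(1+\kappa)}+W_j)
\]
for all $t\in[0,1]$, and this has modulus at least $V_{j-1}^{1-\delta}$. So the packet stays at distance at least
$R_j$ from the origin and from all packets of level at most $j-2$. It remains to compare it with packet $(j-1)'$. At
time $t_{j-1}$ their relative position is $2W_{j-1}(t_{j-2}-t_{j-1})(e_1+e_2)$, up to an error $\lap1$. Their
relative velocity is almost parallel to a coordinate axis. Hence their distance is always
$\gtrsim W_{j-1}V_{j-1}^{-\delta}\gg R_j$.

\medskip
\noindent\textbf{Data.} In the frame of level $j$ we define
\begin{equation}\label{data}
\varphi_j=\chi\Big(\frac{\lambda_jD}{2N_j}\Big)\big[U_j(-T_j)-S(-T_j,0)\K_j(B_j)\big]\qquad(j<n).
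\end{equation}
The second term will cancel the collision with the unperturbed packet $j+1$. For $j=n$ we omit it.

To define $\varphi_{(j+1)'}$, we take $\ell_j^{\Xi'}(0)$ as a datum at time $t_j$, solve the equation backwards to
time $0$, and apply $\chi((D-\xi_{(j+1)'})/2N_{j+1})$. Hypothesis (H3) follows from Proposition \ref{amp},
\eqref{Klip} and the conservation laws.

Let $u_n$ be the solution with datum $\sum_k\varphi_k$. Let $\tilde u_n$ be the solution obtained when $\varphi_n$ is
replaced by $\varphi_n+\Theta_n$. Proposition \ref{dec} applies to both, and we denote their packets by $v_k$ and
$\tilde v_k$.

\subsection{Transmission of the perturbation}
In the frame of level $j$, define
\[
\mathcal E_j=\|v_j(\tau_j)-U_j(\tau_j)\|_\Sigma+\|\tilde v_j(\tau_j)-U_j(\tau_j)-Y_j\|_\Sigma.
\]

\begin{proposition}\label{chain}
For $1\le j\le n$ we have $\mathcal E_j\le\sigma_jV_j^{-\eta/2}$.
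\end{proposition}

\begin{proof}
We argue by downward induction and work in the frame of level $j$, with $V=V_{j+1}$. Let $v$ be either $v_j$ or
$\tilde v_j$, and let $e=v-U_j$. Suppose first that $j<n$. Let $b$ be the profile of packet $j+1$ at the collision
time. Then $b$ is equal to $B_j$ for $u_n$ and to $B_j+Y^j$ for $\tilde u_n$, up to an error
$\lap\mathcal E_{j+1}$ in $\Sigma$.

\medskip
\noindent\textbf{Step 1: from $-T_j$ to $h$.} By \eqref{times}, the propagator $S$ has norm $\lap1$ on this interval.
The cutoff in \eqref{data} changes the datum by at most $V^{-1.9}$ in $L^2$. Indeed, $U_j$ is smooth, the cutoff acts
as the identity on $\K_j(B_j)$, and its commutator with $F'(U_j)$ is $\lap N_j^{-1}$. By \eqref{Klip} and Proposition
\ref{dec}(b), Lemma \ref{stab} applies with $b(t)\le V^{-1+4\kappa}$ and $\sigma=V^{-0.009}$. Thus
\begin{equation}\label{ph1}
\|e\|_2\le2V^{-1+4\kappa},\qquad\|e\|_\Sigma\le2V^{-0.009},\qquad\|e-e_{\rm lin}\|_2\le V^{-1-\alpha}.
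\end{equation}

Next we compute the source in the window. Packet $(j+1)'$ has small mass, and its source is at most $V^{-0.99}$ in
$L^1L^2$. The $L^2$ stability theory of small solutions \cite[Chapter 4]{Ca} shows that its profile at the collision
time is $\ell_j$, up to $V^{-0.9}$ in $L^2$. By \eqref{ph1}, the profile of packet $j$ is $a=U_j(0)$ with the same
accuracy. By Proposition \ref{dec}(a), (b), each of the three packets varies during the window by
$\lap h^{1/2}$ in $L^2$, when seen in its own frame. They are all $\lap1$ in $H^1$. Since
$d(\frac12-\frac1{2p})\le\frac67$, they differ from $a$, $b^\Xi$ and $\ell_j^{\Xi'}$ by $\lap V^{-0.07}$ in $L^{2p}$. As
$h\lap V^{-0.99}$, Proposition \ref{dec}(d) gives
\[
\|f_j-\Pi_j\I(a,b^\Xi+\ell_j^{\Xi'})\|_{L^1([-h,h];L^2)}\lap V^{-1-\alpha}.
\]
In the window, $S(t,t')=e^{i(t-t')\Delta}+O(h)$ as operators on $L^2$. Together with \eqref{data}, \eqref{ph1} and
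Proposition \ref{dec}(c), this yields
\[
\big\|e(h)-S(h,0)[\K_j(b)-\K_j(B_j)]\big\|_2\lap V^{-1-\alpha}.
\]
Let $\Theta=0$ for $u_n$ and $\Theta=\Theta_j$ for $\tilde u_n$. By \eqref{Klip},
\begin{equation}\label{ph1end}
\|e(h)-S(h,0)\Theta\|_2\lap V^{-1}(\mathcal E_{j+1}+V^{-\alpha}),\qquad\|e(h)\|_\Sigma\le2V^{-0.009}.
\end{equation}
If $j=n$, then \eqref{ph1end} holds by the choice of the data, with $h$ replaced by $0$ and $\mathcal E_{n+1}=0$.

\medskip
\noindent\textbf{Step 2: from $h$ to $\tau_j$.} By Proposition \ref{dec}(c), the source is $\lap V^{-1-\alpha}$ in
$L^1L^2$, except during the first half of the window $I_{j-1}$. There it is at most $V^{-1+4\kappa}$, and that time
interval is too short for any amplification. On the whole interval the source is at most $V^{-0.009}$ in
$L^1\Sigma$.

By \eqref{tau} and \eqref{size}, $V^{-1}e^{\gamma\tau}\lap\sigma_j/\sigma_{j+1}$. Proposition \ref{amp}(ii), (iii) and
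\eqref{ph1end} then give
\[
\|e_{\rm lin}(\tau_j)-S(\tau_j,0)\Theta\|_\Sigma\lap\frac{\sigma_j}{\sigma_{j+1}}(\mathcal E_{j+1}+V^{-\alpha})+V^{-0.009}.
\]
Since $\mathcal E_{j+1}\le\sigma_{j+1}$, they also show that Lemma \ref{stab} applies with
$b(t)=V^{-1+C\delta}\sigma_{j+1}e^{\gamma t}$ and some $\sigma\lap\sigma_j$. We conclude that
\[
\mathcal E_j\lap\sigma_j\big(V^{-\eta/2}+V^{-\alpha+\eta}+\sigma_j\big)+V^{-0.009}
\lesssim\sigma_jV_j^{-(1+\kappa)\eta/2}.
\]
The exponent $C$ hidden in $\lap$ does not depend on $j$. Taking $C\delta<\kappa\eta/4$ closes the induction.
\end{proof}

\subsection{Passing to the limit}
If $k$ has level $j$, Proposition \ref{dec}(a) gives $\|v_k(t)\|_{H^s}\lap V_j^s$. We choose $\delta$ so that this is
at most $V_j^{s/2}$. For $V_1$ large, it follows that $\|u_n(0)\|_{H^s}\le\varepsilon$. Moreover,
$\|u_n(0)-\tilde u_n(0)\|_2\lap V_{n+1}^{-1}\to0$.

For each fixed $k$, the functions $v_k(t)$ lie in a compact subset of $L^2$ that does not depend on $n$ or $t$. By
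Lemma \ref{cut}, the same is true of $r(t)$. On a fixed ball, (H2) and Proposition \ref{dec}(a) show that packets of
large level $j$ are $\lap R_j^{-1/2}$ in $L^\infty L^2\cap L^2L^\infty$.

Hence all the $u_n(t)$ lie in one compact subset of $H^s\cap L^2_{\rm loc}$, and $u_n$ is bounded in
$L^2L^\infty_{\rm loc}$. So $F(u_n)$ is bounded in $L^{2/(p-1)}L^2_{\rm loc}$, where $2/(p-1)>1$. By the equation, the
$u_n$ are equicontinuous with values in $H^{-2}_{\rm loc}$. By the Arzel\`a--Ascoli theorem, a subsequence converges
in $C([0,1];H^s)$ and in $C([0,1];L^2_{\rm loc})$ to some $u$. Then $F(u_n)\to F(u)$ in $L^1L^2_{\rm loc}$, so $u$ is a
solution. The same applies to $\tilde u_n$, and the two limits have the same datum $u_0$. This proves (i) and (ii).

To prove (iii), fix $j$ and let $n\ge j$. Let $\phi$ be the function $Y_j$, written in the original variables at time
$t_{j-1}$ and normalized in $L^2$. Then $\|\phi\|_{\Sigma_j}\lap1$. By Proposition \ref{chain} and \eqref{size},
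\[
\Big|\int(\tilde v_j-v_j)(t_{j-1})\,\bar\phi\,dx\Big|\gap\sigma_j.
\]
By frequency separation, a packet $k\ne j$ contributes $\lap|\xi_k-\xi_j|^{-1}$ to the pairing with $\phi$. By Lemma
\ref{cut}(iii), each remainder $r$ contributes $\lap V_j^{-9/10}$. The sum of these terms is much smaller than
$\sigma_j$. Since $\|\phi\|_{H^1}\le V_j^2$, we get
\[
\|\tilde u_n(t_{j-1})-u_n(t_{j-1})\|_{H^{-1}}\ge V_j^{-3}\qquad\text{for all }n\ge j.
\]
The time $t_{j-1}$ depends on $n$, but by \eqref{times} it is $\lesssim\lambda_j^{-2}\log V_j$. Letting $n\to\infty$,
we find a time $0<t\lesssim\lambda_j^{-2}\log V_j$ at which $u(t)\ne\tilde u(t)$. This bound tends to zero as
$j\to\infty$, which proves (iii) and completes the proof of Theorem \ref{main}. \qed

\begin{remark}
The argument does not apply to the cubic equation on the line, as \cite{HKV} requires. The unstable mode of Lemma
\ref{train} needs a transverse variable, and the coefficient $\partial_1\partial_2\partial_3H$ vanishes when $p=3$.
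The assumption $p\ge2$ enters through \eqref{lip}, which reduces the interaction of two packets to a bilinear
expression. We have not treated $1<p<2$, which includes all mass-subcritical powers in dimensions $d\ge4$.
\end{remark}

\end{document}
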